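\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\g}{\mathrm g}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Sum rules and gems for polynomial potentials on the unit circle:
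arbitrary measures, several arcs and several singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gamboa, Nagel and Rouault proved a multi-cut sum rule on the unit circle for
measures whose Verblunsky coefficients are asymptotic to those of the
equilibrium measure. We prove a sum rule with nonnegative terms, and an
$\ell^2$ gem, for every polynomial potential and every measure with infinite
support. Two explicit gems follow. The first is the Killip--Simon theorem for
an arbitrary finite union of arcs. The second is a higher-order Szeg\H o
theorem for any number of singular points of any orders. It replaces the
Lukic conjecture, which was recently disproved.
\end{abstract}

\tableofcontents

\section{Introduction}

A sum rule for orthogonal polynomials on the unit circle $\T$ computes one
quantity in two ways: from a probability measure $\mu$, and from its
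Verblunsky coefficients (V-coefficients) $\alpha=(\alpha_k)_{k\ge0}$. The model
is the Szeg\H o--Verblunsky formula
\[
\K(\sigma\,|\,\mu)=-\sum_{k\ge0}\log(1-|\alpha_k|^2),
\]
where $\sigma$ is the normalized Lebesgue measure and $\K$ the
Kullback--Leibler divergence. Since the terms are nonnegative, one can read
off a \emph{gem}: the left side is finite exactly when $\alpha\in\ell^2$.

Let now $\V$ be a real trigonometric polynomial, with equilibrium measure
$\mu_\V$ and effective potential $\F\ge0$, and let $E=\supp\mu_\V$. The
spectral side becomes
\begin{equation}\label{defI}
\I(\mu)=\K(\mu_\V\,|\,\mu)+\sum_{\zeta\in\supp\mu\setminus E}\F(\zeta),
\end{equation}
a functional which arises as a large deviation rate for spectral measures of
random unitary matrices. Breuer, Simon and Zeitouni \cite{BSZ} found the
coefficient side in the ungapped case $E=\T$. Gamboa, Nagel and Rouault
\cite{GNR} studied symmetric potentials in the gapped case. For explicit
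partial sums $\mathcal R_L(\alpha)$, they proved that $\I(\mu)<\infty$ if and
only if $\sup_L\mathcal R_L<\infty$ \cite[Theorem 4.1]{GNR}. They also proved
that $\I(\mu)=\lim\mathcal R_L$ provided that $\alpha_k-\alpha_k^\V\to0$, where
$\alpha^\V$ are the V-coefficients of $\mu_\V$ \cite[Theorem 4.2]{GNR}.

The terms of $\mathcal R_L$ have no sign, and turning such statements into
$\ell^p$ conditions is a separate problem. In the gapped case it was solved by
Damanik, Killip and Simon \cite{DKS} for spectra of periodic operators with all
gaps open; see also \cite[Proposition 6.2]{GNR} for one arc. On the real line,
Yuditskii \cite{Yu} extended the Killip--Simon theorem \cite{KS} to all finite
unions of intervals. Christiansen, Eichinger and VandenBoom \cite{CEV} built
the unitary version of his magic formula, but to our knowledge the theorem
itself has not been proved on $\T$.

In the ungapped case the problem is that of higher-order Szeg\H o theorems.
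Simon's conjecture \cite[Section 2.8]{Si} holds for low orders \cite{SZ} and for
$\alpha\in\ell^4$ \cite{GZ}. Lukic \cite{Lu} disproved it in general and proposed
a modification, of which several cases were checked in \cite{BSZ}. For one
singular point, sufficiency is due to Yan \cite{Y1}, and necessity is the
subject of the preprint \cite{Pi}. For two points of order three, Yan \cite{Y2}
recently gave a counterexample to the Lukic conjecture, and left open what the
correct conditions are.

This paper contains four results.
\begin{itemize}
\item Theorem \ref{thm:sum} is a sum rule with nonnegative terms for every $\V$
and every $\mu$ with infinite support. It adds a boundary term to
$\mathcal R_L$. This term is needed for two arcs. In the one-cut case it
disappears (Corollary \ref{cor:one}), contrary to \cite[Remark 4.4]{GNR}.
\item Theorem \ref{thm:gem} is an $\ell^2$ gem for every $\V$.
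\item Theorem \ref{thm:KS} is the Killip--Simon theorem for every finite union
of arcs.
\item Theorem \ref{thm:HOS} characterizes every higher-order Szeg\H o class by
$\ell^p$ conditions on explicit polynomials in the V-coefficients.
\end{itemize}
The function in Theorem \ref{thm:gem} is defined by a minimization. The last
two theorems eliminate it for all ungapped and all regular gapped potentials.
We do not eliminate it for the remaining, critical, gapped potentials.

Our proofs do not use large deviations. They start from a step-by-step identity
and semicontinuity, the method of \cite{KS}, \cite{NPVY} and
\cite[Section 2.9]{Si}. We then make the local terms nonnegative by subtracting
a value function, a device from dynamic programming and weak KAM theory
\cite{Fa}. The form of the minimizers is that found by Georgiou and Lindquist
\cite{GL} in the absence of outliers. Lemma \ref{lem:decay} is inspired by
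Remling's analysis of right limits \cite{Re}.

Section \ref{sec:not} fixes the notation, Section \ref{sec:main} states the
results and Section \ref{sec:ex} gives examples. The two general theorems are
proved in Section \ref{sec:gen}, and the two explicit gems in Section
\ref{sec:proofs}.

\section{Notations and definitions}\label{sec:not}

We write $x_{[p,q]}=(x_p,\dots,x_q)$, $(S\alpha)_k=\alpha_{k+1}$ and
$u^\sharp(z)=\overline{u(1/\bar z)}$. A Laurent polynomial has degree at most
$d$ if it is a combination of the $z^k$ with $|k|\le d$. Boundary values are
taken from inside the unit disk $\D$.

\subsection{Schur functions and matrix representation}

The following facts can be found in \cite[Chapters 1, 3 and 4]{Si}. Probability
measures $\mu=w\sigma+\mu_s$ with infinite support correspond bijectively to
sequences $\alpha\in\D^{\mathbb N_0}$, and we write $\I(\alpha)=\I(\mu)$. The
Schur function $f$ of $\mu$ is defined by
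$\frac{1+zf}{1-zf}=\int\frac{\zeta+z}{\zeta-z}\dd\mu(\zeta)$. If $f_1$ is the
Schur function of $S\alpha$, then
\begin{equation}\label{schur}
f=\frac{\alpha_0+zf_1}{1+\bar\alpha_0zf_1},\qquad
w=\frac{1-|f|^2}{|1-zf|^2}.
\end{equation}
For $\lambda\in\T$, the sequence $\lambda\alpha$ has Schur function
$\lambda f$. Its measure and density are denoted by $\mu_\lambda$ and
$w_\lambda$.
\begin{itemize}
\item[(F1)] The $k$-th Taylor coefficient of $f$ is
$\alpha_k\prod_{j<k}(1-|\alpha_j|^2)$ plus a polynomial in $\alpha_{[0,k-1]}$
and the conjugates. So prescribing $\alpha_{[0,L-1]}$ amounts to prescribing
the moments of order at most $L$. The Toeplitz determinants of $\mu$ are
products of powers of the $1-|\alpha_j|^2$.
\item[(F2)] Let $\mathcal G_L(\alpha)$ be the $L\times L$ section of the GGT
matrix, that is, the compression of multiplication by $z$ to the polynomials of
degree less than $L$. Then $\Phi_L^*(z;\alpha)=\det(1-z\overline{\mathcal G_L})$
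has no zero in $\overline\D$, and is a polynomial in $z$, $\alpha_{[0,L-1]}$ and
$\bar\alpha_{[0,L-1]}$. If $\alpha_k=0$ for $k\ge L$, then
$w=|\Phi_L^*|^{-2}\prod_{j<L}(1-|\alpha_j|^2)$.
\item[(F3)] The support of $\mu$ has no accumulation point in an open arc if
and only if $f$ continues analytically across the arc with $|f|=1$ on it. The
support points in the arc are then the zeros of $1-zf$, and these are simple.
\end{itemize}
We also use Rakhmanov's theorem and its version for an arc
\cite[Corollary 9.1.11, Theorem 13.4.4]{Si}. If $w>0$ a.e.\ on $\T$, then
$\alpha_n\to0$. If the essential support of $\mu$ is a proper arc on which
$w>0$ a.e., then $|\alpha_n|$ and $\alpha_n\bar\alpha_{n+1}$ have nonzero
limits which depend only on the arc.

\subsection{Potentials}

Let $\V(z)=\sum_{k=1}^d(v_kz^k+\bar v_kz^{-k})$ with $d\ge1$, $v_k\in\C$ and
$v_d\ne0$. The equilibrium measure $\mu_\V$ minimizes
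$\int\V\dd\mu-\iint\log|z-\zeta|\dd\mu\dd\mu$. It is the only probability measure
for which, with a suitable constant,
\[
\F(z)=\V(z)-2\int\log|z-\zeta|\dd\mu_\V(\zeta)-\mathrm{const}
\]
is nonnegative on $\T$ and zero on $E=\supp\mu_\V$. For $z\in\D$ put
\[
C_\V(z)=\int\frac{\zeta+z}{\zeta-z}\dd\mu_\V(\zeta),\qquad
y(z)=C_\V(z)+z\V'(z).
\]
Stationarity of the energy under diffeomorphisms of $\T$ gives the classical
loop equation
$1-C_\V(z)^2=2\int\frac{\zeta+z}{\zeta-z}\zeta\V'(\zeta)\dd\mu_\V(\zeta)$. Hence
$y^2$ is a Laurent polynomial. So $y$ is continuous up to $\T$, we have
$\mu_\V=\rho\sigma$, and
\begin{equation}\label{eq:y}
\rho=\Re y,\qquad \partial_\theta\F(e^{i\theta})=-\Im y(e^{i\theta}),\qquad
y=\rho\ \text{ on }E .
\end{equation}
Both $E$ and $\Omega=\{\F>0\}$ are finite unions of arcs. When $E\ne\T$, we call
$\V$ \emph{regular} if $\rho\asymp\dist(\cdot,\T\setminus E)^{1/2}$ on $E$ and
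$\F\asymp\dist(\cdot,E)^{3/2}$ off $E$.

The sum in \eqref{defI} is infinite if $\supp\mu$ accumulates at a point of
$\Omega$. Under assumption (A3) of \cite{GNR}, which reads
$\Omega=\T\setminus E$, the functional $\I$ is therefore the rate function of
that paper. We do not assume (A3) in general.

Set $\tr\V(\mathcal G_L)=2\Re\sum_kv_k\tr\mathcal G_L^k$,
$\varkappa=\int\F\dd\sigma$, and
\[
\Sigma_L(\alpha)=\tr\V(\mathcal G_L(\alpha))-\sum_{j<L}\log(1-|\alpha_j|^2)
+L\varkappa,\qquad
\mathcal R_L(\alpha)=\Sigma_L(\alpha)-\Sigma_L(\alpha^\V).
\]
These are functions of $\alpha_{[0,L-1]}$. For $x\in\D^d$ define
\[
\Psi(x)=\inf\{\I(\beta):\beta_{[0,d-1]}=x\},\qquad \B(x)=\Psi(x)-\Sigma_d(x),
\]
and for $x\in\D^{d+1}$ define
\[
G(x)=\Sigma_{d+1}(x)-\Sigma_d(x_{[1,d]}),\qquad
h(x)=G(x)+\Psi(x_{[1,d]})-\Psi(x_{[0,d-1]}).
\]
A sequence $t$ is \emph{extremal} if $\I(t)=\Psi(t_{[0,d-1]})$. We shall see
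that every $x\in\D^d$ begins an extremal sequence. We choose one arbitrarily,
call it $t(x)$, and put $\phi(x)=t_d(x)$. By Lemma \ref{lem:ext} below, the
extremal sequences lie in a finite-dimensional algebraic family.

\section{Main results. Sum rules and gems}\label{sec:main}

In this section $\mu=w\sigma+\mu_s$ is any probability measure on $\T$ with
infinite support, and $\alpha$ is its sequence of V-coefficients.

\begin{theorem}[Sum rule]\label{thm:sum}
For every $\V$, the function $h$ is nonnegative. The function $\B$ is bounded
and Lipschitz, and $\B(\lambda x)=\B(x)$ for $\lambda\in\T$. In $[0,\infty]$,
\begin{align}
\I(\mu)&=\Psi(\alpha_{[0,d-1]})+\sum_{n\ge0}h(\alpha_{[n,n+d]})\label{sr1}\\
&=\lim_{L\to\infty}\Big(\mathcal R_L(\alpha)+\B(\alpha_{[L-d,L-1]})
-\B(\alpha^\V_{[L-d,L-1]})\Big).\label{sr2}
\end{align}
\end{theorem}

As $\B$ is bounded and Lipschitz, \eqref{sr2} gives back both results of
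\cite{GNR} recalled in the introduction.

\begin{corollary}\label{cor:one}
If $E$ is a single proper arc and $\F>0$ off $E$, then
$\I(\mu)=\lim_L\mathcal R_L(\alpha)$ for every $\mu$.
\end{corollary}

\begin{theorem}[General gem]\label{thm:gem}
For every $\V$,
\[
\I(\mu)<\infty\iff
\sum_{n\ge0}|\alpha_{n+d}-\phi(\alpha_n,\dots,\alpha_{n+d-1})|^2<\infty .
\]
\end{theorem}

Let now $E\ne\T$ be any union of $m\ge1$ disjoint nondegenerate closed arcs.
For $t\in\D^{\mathbb Z}$, let $f_+$ and $f_-$ be the Schur functions of
$(t_0,t_1,\dots)$ and $(-\bar t_{-1},-\bar t_{-2},\dots)$. The
\emph{isospectral torus} $\mathcal T_E$ is the set of $t$ such that
\begin{itemize}
\item[(T1)] $zf_-=\bar f_+$ a.e.\ on $E$;
\item[(T2)] $zf_+f_-$ continues analytically across $\T\setminus E$, and takes
values in $\T\setminus\{1\}$ there.
\end{itemize}
This is the usual shift-invariant set of reflectionless two-sided CMV matrices
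with spectrum $E$; see \cite{PY} and \cite[Section 1.2]{CEV}.

\begin{theorem}[Gapped gem]\label{thm:KS}
For each $N\ge m$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\displaystyle\int_E\dist(z,\T\setminus E)^{1/2}\log w\dd\sigma>-\infty$
\ and \ $\displaystyle\sum_{\zeta\in\supp\mu\setminus E}\dist(\zeta,E)^{3/2}<\infty$.
\item[(ii)] $\displaystyle\sum_{n\ge0}\ \inf_{t\in\mathcal T_E}\ 
\sum_{k=0}^N|\alpha_{n+k}-t_k|^2<\infty$.
\end{enumerate}
\end{theorem}

For a regular potential with support $E$, condition (i) says exactly that
$\I(\mu)<\infty$.

Finally, let $\zeta_1,\dots,\zeta_J\in\T$ be distinct, let $m_j\ge1$ be
integers, and put $d=\sum_jm_j$ and
\[
p(z)=\prod_j(1-\bar\zeta_jz)^{m_j},\qquad
p_{jk}(z)=\frac{p(z)}{(1-\bar\zeta_jz)^k},\qquad
\tau_{jk}=\frac{m_j+1}{m_j+1-k}\qquad(0\le k\le m_j).
\]
For a polynomial $r=\sum_{k=0}^dr_kz^k$ and $x\in\D^{d+1}$ define
\begin{equation}\label{defX}
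X_r(x)=\sum_{s\ge0}\ \sum_{0\le k_0<k_1<\dots<k_{2s}\le d}
\bar r_{k_0-k_1+\dots+k_{2s}}\ x_{k_0}\bar x_{k_1}x_{k_2}\cdots
\bar x_{k_{2s-1}}x_{k_{2s}} .
\end{equation}

\begin{theorem}[Ungapped gem]\label{thm:HOS}
We have $\int|p|^2\log w\dd\sigma>-\infty$ if and only if
\begin{equation}\label{HOS}
\big(X_{p_{jk}}(\alpha_{[n,n+d]})\big)_{n\ge0}\in\ell^{2\tau_{jk}}
\qquad\text{for all $j$ and all }0\le k\le m_j .
\end{equation}
\end{theorem}

Suppose we keep only the terms $s=0$ in \eqref{defX}. The cases $k=0$ and
$k=m_j$ of \eqref{HOS} then become
\[
\prod_i(S-\bar\zeta_i)^{m_i}\alpha\in\ell^2,\qquad
\prod_{i\ne j}(S-\bar\zeta_i)^{m_i}\alpha\in\ell^{2m_j+2},
\]
which is Lukic's condition in the form given in \cite{BSZ}. The terms $s\ge1$
are the missing correction.

\section{Examples}\label{sec:ex}

\subsection{Gapped phase}

\paragraph{The Gross--Witten model.} Let $\V=\g\cos\theta$ with $\g>1$, and put
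$\gamma=\sqrt{1-1/\g}$. The V-coefficients $\alpha^\g_k$ of $\mu_\V$ tend to
$-\gamma$ \cite[Section 6.1]{GNR}. By Corollary \ref{cor:one}, the identity
$\I(\mu)=\lim\mathcal R_L$ holds for all $\mu$.

Remark 4.4 of \cite{GNR} proposes a counterexample by comparing the constant
sequences $\gamma$ and $-\gamma$. Their coefficient sides differ by
$2\g\gamma$, and their spectral sides by
$\log\frac{1+\gamma}{1-\gamma}+\F(1)$. These two numbers are in fact equal,
because
\[
\F(1)=4\g\int_{\sqrt{1-\gamma^2}}^1\sqrt{u^2-(1-\gamma^2)}\dd u
=2\g\gamma-\log\frac{1+\gamma}{1-\gamma}.
\]
The change of variable in \cite[Appendix D.2]{GNR} has $\sqrt{1-\gamma}$ in
place of $\sqrt{1-\gamma^2}$.

\paragraph{Two arcs.} For $\V=\frac\g2\cos2\theta$ with $\g>1$, the measure
$\mu_\V$ is the lift of the previous one by $z\mapsto z^2$. Thus
$\alpha^\V=(0,\alpha_0^\g,0,\alpha_1^\g,\dots)$, and the numbers
$\Sigma_{L+1}(\alpha^\V)-\Sigma_L(\alpha^\V)-\varkappa$ have the two distinct
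limit points $0$ and $\log\g-\g+1$. Take $\alpha=S\alpha^\V$. By Proposition
\ref{prop:step} below, $\I(\alpha)<\infty$, and $\mathcal R_L(\alpha)$ differs
from those numbers by a constant. So $\mathcal R_L(\alpha)$ has no limit, and
the boundary term in \eqref{sr2} cannot be dropped.

This potential and the gapped $(2,0)$ potentials are regular. Theorem
\ref{thm:KS} therefore supplies the coefficient conditions asked for in
\cite[Sections 6.2 and 6.3]{GNR}.

\subsection{Ungapped phase}

For $p=(1-z)^2$ we get
$X_p=\alpha_{n+2}-2\alpha_{n+1}+\alpha_n-2\alpha_n\bar\alpha_{n+1}\alpha_{n+2}$.
For $p=(1-z)^3(1+iz)^3$ and $\alpha_n=a+b(-i)^n$, the linear part of $X_p$
vanishes, and the component of frequency $i^n$ of the cubic part is
$-8(1+i)a^2\bar b\,i^n$. If $a=b=c(n+1)^{-3/20}$, this component is not in
$\ell^2$, while the terms of higher degree and the errors due to the variation
of $a$ and $b$ are. So \eqref{HOS} fails, and we recover the counterexample of
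\cite{Y2}.

\section{From a step-by-step identity to sum rules and gems}\label{sec:gen}

\subsection{The step-by-step identity}

If $\log D=\sum_{k\ge1}c_kz^k$ near $0$, put
$\Lambda(D)=-2\Re\sum_{k=1}^dk\bar v_kc_k$. By (F2),
$\Lambda(\Phi_L^*)=\tr\V(\mathcal G_L)$.

\begin{lemma}\label{lem:PJ}
Let $D$ be analytic and zero-free in $\D$, with $D(0)=1$ and bounded argument.
Suppose that $D$ continues meromorphically across $\Omega$, and that
$D/\bar D=\mathrm{const}\cdot z^\nu$ on $\Omega$, with $\nu\in\{0,1\}$. Then
\[
\int\log|D|^2\dd\mu_\V=\Lambda(D)+\nu\varkappa
-\sum_{\zeta\in\Omega}\ord_\zeta(D)\,\F(\zeta),
\]
where the sum is the limit of the sums over compact arcs exhausting the
components of $\Omega$.
\end{lemma}

\begin{proof}
Let $\xi=\Im\log D$. The function $\log D$ is in $H^2$ and vanishes at $0$. The
function $C_\V$ is bounded, with boundary values $\rho+i\partial_\theta(\V-\F)$
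by \eqref{eq:y}. The real part of $\int C_\V\log D\dd\sigma=0$ gives
\[
\int\log|D|^2\dd\mu_\V=2\int\xi\,\partial_\theta\V\dd\sigma
-2\int_\Omega\xi\,\partial_\theta\F\dd\sigma .
\]
The first term is $\Lambda(D)$ by Parseval's formula. Since $\xi$ is bounded
and $\F=0$ on $\partial\Omega$, integration by parts turns the second term into
$\frac1\pi\int_\Omega\F\dd\xi$. On $\Omega$, the function $\xi$ jumps by
$-\pi\ord_\zeta(D)$ at $\zeta$ and has derivative $\nu/2$ between the jumps.
\end{proof}

\begin{proposition}\label{prop:step}
For all $\alpha$, all $L>d$ and all $\lambda\in\T$,
\begin{gather}
\I(\alpha)=G(\alpha_{[0,d]})+\I(S\alpha),\qquad
G(\alpha_{[0,d]})=\Sigma_L(\alpha)-\Sigma_{L-1}(S\alpha),\label{step}\\
\I(\lambda\alpha)-\Sigma_d(\lambda\alpha)=\I(\alpha)-\Sigma_d(\alpha).\label{rot}
\end{gather}
Moreover there is a polynomial $G_0$ in $x_{[0,d-1]}$ and the conjugates such
that
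\begin{equation}\label{twist}
G(x)=-\log(1-|x_0|^2)+G_0
-2d\,\Re\Big(\bar v_d(1+\bar x_0)\,x_d\prod_{0<k<d}(1-|x_k|^2)\Big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{schur} and (F3), the supports attached to $\alpha$, $S\alpha$ and
$\lambda\alpha$ either all accumulate in $\Omega$, or none does. In the first
case the three values of $\I$ are infinite. Assume the second, and let
\[
D=\frac{(1-zf)(1+\bar\alpha_0zf_1)}{1-zf_1}
=\frac{1-\alpha_0z+(\bar\alpha_0-z)zf_1}{1-zf_1}.
\]
Each of the three factors has positive real part, so $\arg D$ is bounded. By
\eqref{schur}, the density attached to $S\alpha$ is $w|D|^2/(1-|\alpha_0|^2)$,
and $D/\bar D=z$ on $\Omega$. There $\ord D$ is the indicator of the support
for $\alpha$ minus the indicator of the support for $S\alpha$. Lemma
\ref{lem:PJ} shows that the two entropies are finite together, that the two
outlier sums are finite together, and that
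\[
\I(\alpha)=-\log(1-|\alpha_0|^2)+\Lambda(D)+\varkappa+\I(S\alpha).
\]
By (F1), $\Lambda(D)$ is a polynomial in $\alpha_{[0,d]}$ and the conjugates.
To compute it we may assume that $\alpha_k=0$ for $k\ge L$. Then
$D=\Phi_L^*(\cdot;\alpha)/\Phi_{L-1}^*(\cdot;S\alpha)$, since both sides are
outer, equal $1$ at $0$, and have the same modulus on $\T$ by (F2). This proves
\eqref{step}. Among $c_1,\dots,c_d$, only $c_d$ involves $\alpha_d$, through the
term $(1+\bar\alpha_0)\alpha_d\prod_{0<k<d}(1-|\alpha_k|^2)$. This proves
\eqref{twist}.

For \eqref{rot} take $D=(1-zf)/(1-\lambda zf)$. Then $w_\lambda=w|D|^2$, and
$D/\bar D=\bar\lambda$ on $\Omega$. So
$\I(\alpha)=\Lambda(D)+\I(\lambda\alpha)$. Here $\Lambda(D)$ depends only on
$\alpha_{[0,d-1]}$, and $D=\Phi_d^*(\cdot;\alpha)/\Phi_d^*(\cdot;\lambda\alpha)$
when $\alpha_k=0$ for $k\ge d$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sum} and Corollary \ref{cor:one}}

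Applying \eqref{step} $d$ times to a concatenation $(x,\beta)$ gives
\[
\B(x)=\inf_\beta\big\{\Sigma_{2d}(x,\beta)-\Sigma_d(x)-\Sigma_d(\beta)
+\I(\beta)\big\}.
\]
The logarithms cancel, so the first three terms form a fixed polynomial in $x$,
$\beta_{[0,d-1]}$ and the conjugates. Since $\inf\I=\I(\alpha^\V)=0$, the function
$\B$ is bounded and Lipschitz. It is rotation invariant by \eqref{rot}.

The functional $\I$ is weakly lower semicontinuous. This is classical for $\K$.
For the outlier sum it holds because $\F$ is continuous and nonnegative, and
each support point of a weak limit is a limit of support points. Also
$\I=\infty$ on measures with finite support. By compactness and (F1), the
minimum
\[
\I_L(\alpha)=\min\{\I(\beta):\beta_{[0,L-1]}=\alpha_{[0,L-1]}\}
\]
is attained. In particular $t(x)$ exists. The sequence $\I_L(\alpha)$ is
nondecreasing and at most $\I(\alpha)$, and the minimizers converge weakly to
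$\mu$ as $L\to\infty$. Hence $\I_L(\alpha)\uparrow\I(\alpha)$. By \eqref{step},
for $L\ge d$,
\[
\I_L(\alpha)=\sum_{n<L-d}G(\alpha_{[n,n+d]})+\Psi(\alpha_{[L-d,L-1]})
=\Sigma_L(\alpha)+\B(\alpha_{[L-d,L-1]}).
\]
So $h(\alpha_{[n,n+d]})=\I_{n+d+1}(\alpha)-\I_{n+d}(\alpha)\ge0$, and
\eqref{sr1} follows. Subtracting $\I_L(\alpha^\V)=0$ gives \eqref{sr2}.

We turn to the corollary. If $\I(\mu)=\infty$, it follows from the boundedness
of $\B$. Otherwise Rakhmanov's theorem for an arc applies to both $\mu$ and
$\mu_\V$. Hence there are $\lambda_L\in\T$ with
$\alpha_{[L-d,L-1]}-\lambda_L\alpha^\V_{[L-d,L-1]}\to0$. As $\B$ is Lipschitz and
rotation invariant, the boundary term in \eqref{sr2} tends to zero. \qed

\subsection{Proof of Theorem \ref{thm:gem}}

By \eqref{sr1}, a sequence is extremal if and only if $h$ vanishes on all its
windows. By \eqref{rot}, rotations of extremal sequences are extremal. Since
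$\B$ is bounded,
\[
h(x)=-\log(1-|x_d|^2)+O(1)
\]
uniformly in $x$. So there is $r_0<1$ such that $|t_k|\le r_0$ for all extremal
$t$ and all $k\ge d$. For the same reason, $\I(\alpha)<\infty$ implies
$\sup_k|\alpha_k|<1$. From now on we write
\[
h_n=h(\alpha_{[n,n+d]}),\qquad t^n=t(\alpha_{[n,n+d-1]}).
\]
The necessity part of the theorem is the case $k=d$ of the following lemma.

\begin{lemma}\label{lem:shadow}
If $\I(\alpha)<\infty$, then $(\alpha_{n+k}-t^n_k)_{n\ge0}\in\ell^2$ for each
fixed $k\ge0$.
\end{lemma}

\begin{proof}
Let $r<1$ be an upper bound for $r_0$ and all $|\alpha_k|$. For a sequence
$\beta$ bounded by $r$ and $i\ge d$, consider
\[
u_i(\beta)=\sum_{l=i-d}^ih(\beta_{[l,l+d]})
=\sum_{l=i-d}^iG(\beta_{[l,l+d]})+\Psi(\beta_{[i+1,i+d]})-\Psi(\beta_{[i-d,i-1]}).
\]
The two values of $\Psi$ do not involve $\beta_i$. As a function of $\beta_i$,
therefore, $u_i$ is nonnegative and smooth, with uniformly bounded first and
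second derivatives on $|\beta_i|\le(1+r)/2$. A short step against the gradient
shows that $|\partial u_i/\partial\bar\beta_i|^2\le Cu_i$. By \eqref{twist},
\begin{equation}\label{EL}
\frac{\partial u_i}{\partial\bar\beta_i}
=-d\,\bar v_d\,\beta_{i+d}\prod_{i<l<i+d}(1-|\beta_l|^2)
+\Gamma(\beta_{[i-d,i+d-1]}),
\end{equation}
where $\Gamma$ is a fixed smooth function on $\D^{2d}$.

Fix $n\ge d$ and put $\varepsilon_n^2=\sum_{l=n-d}^{n+k}h_l$. The sequence
$\tilde\alpha=(\alpha_{[0,n-1]},t^n)$ agrees with $\alpha$ up to index $n+d-1$,
and $h$ vanishes on its windows starting at $n$ or later. So for
$n\le i\le n+k$, the expression \eqref{EL} is $O(\varepsilon_n)$ both at $\alpha$
and at $\tilde\alpha$. The coefficient of $\beta_{i+d}$ is bounded away from
zero. Induction on $i$ gives
$|\alpha_{i+d}-\tilde\alpha_{i+d}|\le C_k\varepsilon_n$ in this range. Finally
$(\varepsilon_n)\in\ell^2$ by \eqref{sr1}.
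\end{proof}

Conversely, suppose that the series in the theorem converges. Since
$|\phi|\le r_0$, we have $\sup_k|\alpha_k|<1$. Let $t^{n,a}$ be the sequence
$t^n$ with its entry of index $d$ replaced by $a$. By \eqref{step} and
\eqref{twist}, the function $a\mapsto\I(t^{n,a})-\I(t^n)$ is smooth, with second
derivatives bounded on compact subsets of $\D$, uniformly in $n$. It is
nonnegative and vanishes at $a=t^n_d$. At $a=\alpha_{n+d}$ it is at least $h_n$,
by \eqref{sr1}. So $h_n\le C|\alpha_{n+d}-t^n_d|^2$, and $\I(\alpha)<\infty$. \qed

\section{Proofs of the explicit gems}\label{sec:proofs}

\subsection{Extremal sequences}

\begin{lemma}\label{lem:ext}
Let $t$ be extremal, with measure $\mu$ and Schur function $f$. There are
Laurent polynomials $a=a^\sharp$ of degree at most $d$ and
$b\in\operatorname{span}(z^{-d},\dots,z^{d-1})$ such that
\[
\mu_\V=U_\lambda\mu_\lambda\quad\text{with}\quad U_\lambda=a-\Re(\lambda zb)
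\qquad(\lambda\in\T).
\]
Moreover $a+\rho=2\rho/(1-|f|^2)$ a.e.\ on $E$, and in $\D\setminus\{0\}$
\begin{equation}\label{lax}
f\,(a+y)=b,\qquad a^2-bb^\sharp=y^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be real and bounded, with $\int\varphi z^k\dd\mu=0$ for $|k|\le d$.
For small $\varepsilon$, the measure $(1+\varepsilon\varphi)\mu$ has the same
support and the same first $d$ V-coefficients as $\mu$. Its value of $\I$ is
$\I(\mu)-\int\log(1+\varepsilon\varphi)\dd\mu_\V$. So $\int\varphi\dd\mu_\V=0$.
By linear algebra, $\mu_\V=U_1\mu$ for a real trigonometric polynomial $U_1$ of
degree at most $d$. The same argument for $\lambda t$ gives $U_\lambda$. By
\eqref{schur}, a.e.\ on $E$,
\[
U_\lambda=a-\Re(\lambda zb),\qquad\text{where}\quad
a=\rho\,\frac{1+|f|^2}{1-|f|^2},\quad b=\frac{2\rho f}{1-|f|^2}.
\]
Taking $\lambda=\pm1,\pm i$, we see that $a$ and $zb$ agree a.e.\ on $E$ with
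Laurent polynomials of degree at most $d$. The identities \eqref{lax} hold a.e.\
on $E$, where $y=\rho$. They extend to $\D\setminus\{0\}$ by the boundary
uniqueness theorem. The first one shows that $b=O(z^{-d})$ at $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:KS}}

\paragraph{Step 1: two regular potentials with support $E$.}
Let $R$ be the polynomial of degree $2m$ with simple zeros at the endpoints of
$E$, normalized so that $|R(0)|=1$ and $z^{-m}R$ is positive inside $E$ and
negative in the gaps. Fix a branch of $\sqrt R$ in $\D$. Let $\mathcal Q$ be the
real space of Laurent polynomials with $q^\sharp=z^mq$. For $q\in\mathcal Q$, the
function $y=q\sqrt R$ is real on $E$ and imaginary in the gaps.

Call $q\in\mathcal Q$ \emph{admissible} if $y$ has integral zero over each gap,
and $q$ has exactly one simple zero in each gap and no other zero on $\T$. When
we pass a zero of $y$ of order $\nu$ counterclockwise, $\arg y$ drops by
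$\pi\nu$. So $y$ has the same sign on all arcs of $E$, and we normalize $q$ by
$\int_Ey\dd\sigma=1$. Let $\V$ be the potential for which $z\V'$ has the same
principal part at $0$ as $y$. Then $y-z\V'$ is analytic in $\D$, equals $1$ at
$0$, and has real part $y\mathbf 1_E$ on $\T$. As in \eqref{eq:y}, the effective
potential of $y\mathbf 1_E\sigma$ has derivative $-\Im y$. This derivative
vanishes on $E$. In each gap it is first positive, then negative, and has
integral zero. Hence $\mu_\V=y\mathbf 1_E\sigma$, and $\V$ is regular.

The space $\mathcal Q\cap\operatorname{span}(z^{-m},\dots,1)$ has dimension
$m+1$, so it contains some $q_1\ne0$ with vanishing gap integrals. This $q_1$
has a zero $\eta_j$ in each of the $m$ gaps. These zeros are thus simple, and
there are no others. So $q_1$ is admissible, and its potential $\V_1$ has degree
$m$.

The real functions $z^{m/2}q$, $q\in\mathcal Q$, are dense among the real
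continuous functions on the closure of the gaps. So the $m$ gap integrals and
the $m$ evaluations at the $\eta_j$ are linearly independent on $\mathcal Q$.
Choose $q\in\mathcal Q$ with vanishing gap integrals and all $q(\eta_j)\ne0$. For
small $\varepsilon\ne0$, the function $q_1+\varepsilon q$ is admissible. Call its
normalization $q_2$, and its potential $\V_2$. Then
\begin{equation}\label{twopot}
q_2\,\mu_{\V_1}=q_1\,\mu_{\V_2},\qquad q_2(\eta_j)\ne0\quad(1\le j\le m).
\end{equation}
For each of the two potentials, (i) is equivalent to $\I(\mu)<\infty$.

\paragraph{Step 2: (ii) implies (i).}
We use $\V_1$, so that $d=m$. Let $t\in\mathcal T_E$, and let $\mu_+$ and $w_+$
be the measure and density of $(t_k)_{k\ge0}$. We claim that this sequence is
extremal. Let $\mu'$, with density $w'$ and Schur function $f$, have the same
first $d$ V-coefficients and $\I(\mu')<\infty$. The functions $f_\pm$ are factors
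of $zf_+f_-$ in the Schur class. By (T2) they continue across the gaps with
modulus one. Apply Lemma \ref{lem:PJ} to
\[
D=\frac{(1-zf)(1-zf_+f_-)}{(1-zf_+)(1-zff_-)} .
\]
We have $D=1+O(z^{d+1})$, so $\Lambda(D)=0$. On $\Omega$ we have $D/\bar D=1$ and,
by (T2), $\ord D\le\mathbf 1_{\supp\mu'}-\mathbf 1_{\supp\mu_+}$. By (T1), a.e.\ on
$E$,
\[
|D|^2=\frac{w_+}{w'}\cdot\frac{(1-|f|^2)(1-|f_+|^2)}{|1-f\bar f_+|^2}
\le\frac{w_+}{w'} .
\]
Therefore
\[
\K(\mu_\V|\mu')-\K(\mu_\V|\mu_+)\ge\int\log|D|^2\dd\mu_\V
\ge\sum_{\supp\mu_+}\F-\sum_{\supp\mu'}\F,
\]
which proves the claim. By shift invariance, $h$ vanishes on all windows of $t$,
and $|t_k|\le r_0$ for all $k\in\mathbb Z$.

Replace $t_{[0,d]}$ by $x\in\D^{d+1}$, and add the values of $h$ on the windows
starting at $-d,\dots,d$. The terms $\Psi$ telescope, and the two that remain do
not involve $x$. So the sum is a smooth nonnegative function of $x$. It vanishes
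at $t_{[0,d]}$ and dominates $h(x)$. Hence $h(x)\le C|x-t_{[0,d]}|^2$ for $x$
close to $t_{[0,d]}$, uniformly in $t$. Now (ii) gives $\sum h_n<\infty$, and (i)
follows from \eqref{sr1}.

\paragraph{Step 3: (i) gives an approximate algebraic equation.}
The objects below depend on $n$. We write $u\equiv v$ if $u-v$ is square summable
in $n$. For Laurent polynomials and power series this is meant for each
coefficient. For $i=1,2$, let $t^{n,i}$ be the sequence $t^n$ for the potential
$\V_i$. Let $\mu^i,f^i,a^i,b^i,U^i_\lambda$ be its data from Lemma \ref{lem:ext}.
All these sequences are bounded by some $r<1$. By (F1), their Toeplitz matrices
of any fixed size are uniformly positive definite. Since
$U^i_\lambda\mu^i_\lambda=\mu_{\V_i}$, the coefficients of $U^i_\lambda$ are
bounded in $n$.

By Lemma \ref{lem:shadow}, $t^{n,1}_k\equiv\alpha_{n+k}\equiv t^{n,2}_k$ for each
$k$. So $\int z^k\dd\mu^1_\lambda\equiv\int z^k\dd\mu^2_\lambda$, and
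\eqref{twopot} gives
\[
\int z^k\,(q_2U^1_\lambda-q_1U^2_\lambda)\dd\mu^1_\lambda\equiv0
\qquad(k\in\mathbb Z).
\]
By positive definiteness, $q_2U^1_\lambda\equiv q_1U^2_\lambda$. Evaluating at
$\eta_j$ with $\lambda=\pm1,\pm i$ gives $a^1(\eta_j)\equiv b^1(\eta_j)\equiv0$.
Division by $q_1$ now yields polynomials $a,b$ with bounded coefficients such
that $a^1\equiv q_1a$ and $b^1\equiv q_1b$. After symmetrizing $a$, we have
\begin{equation}\label{space}
\deg a\le m,\qquad z^ma^\sharp=a,\qquad \deg b\le m-1 .
\end{equation}
Put $c=z^mb^\sharp$. From \eqref{lax},
\begin{equation}\label{approx}
a^2-bc\equiv R,\qquad f^1(a+\sqrt R)\equiv b .
\end{equation}
Also $a^1\ge q_1\sqrt R\ge0$ on $E$. Hence $a/\sqrt R\ge1-o(1)$ at the midpoint of
each arc of $E$.

\paragraph{Step 4: (i) implies (ii).}
Consider the map $(a,b)\mapsto a^2-bc$, from the real space \eqref{space} to the
polynomials $\Delta$ with $z^{2m}\Delta^\sharp=\Delta$. We check that it is a
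submersion at every solution of $a^2-bc=R$. At such a point $a(0)^2=R(0)\ne0$,
so $\deg a=m$. The polynomials $a,zb,c$ have no common zero, because $R$ has no
double zero. So $zb$ and $c$ generate the unit ideal of $\C[z]/(a)$. Every
$\Delta$ of degree at most $2m$ can thus be written
\[
\Delta=2a\dot a-c\dot b-b\dot c,\qquad
\deg\dot a\le m,\quad\deg\dot b<m,\quad\deg\dot c\le m,\quad\dot c(0)=0 .
\]
If $z^{2m}\Delta^\sharp=\Delta$, then $z^m(\dot a^\sharp,\dot c^\sharp,\dot b^\sharp)$
is another solution, and the average of the two is tangent to \eqref{space}.

The pairs $(a,b)$ of Step 3 are bounded, and their limit points are solutions.
By compactness, the implicit function theorem and \eqref{approx}, there are for
large $n$ exact solutions $(\hat a,\hat b)\equiv(a,b)$. Let $\hat c=z^m\hat b^\sharp$
and $M=\hat a/\sqrt R\in H^1$. In the gaps $M$ is imaginary. On $E$ it is real,
with $M^2=1+|\hat b|^2/|R|\ge1$, and for large $n$ it is positive at the
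midpoints. So $M\ge1$ on $E$, and $\Re M>0$ in $\D$. Define
\[
f_+=\frac{\hat b}{\sqrt R\,(1+M)},\qquad f_-=\frac{\hat c}{z\sqrt R\,(1+M)},
\qquad\text{so that}\quad zf_+f_-=\frac{M-1}{M+1}.
\]
The functions $f_\pm$ are in $H^1$, and $|f_\pm|^2=|M-1|/|M+1|\le1$ on $\T$, with
strict inequality inside $E$. So they are Schur functions of infinite sequences.
Condition (T2) is clear, and (T1) holds because
$\overline{\sqrt R}=z^{-m}\sqrt R$ on $E$. Thus $f_\pm$ define some
$t\in\mathcal T_E$.

Since $|\hat a(0)+\sqrt{R(0)}|\ge1$, the second relation in \eqref{approx} gives
$f_+\equiv f^1$. By (F1), $t_k\equiv t_k^{n,1}\equiv\alpha_{n+k}$ for each
$k\ge0$. This is (ii). \qed

\subsection{Proof of Theorem \ref{thm:HOS}}

Multiply $p$ by a constant so that $\rho=pp^\sharp$ has integral one. Let $\V$ be
the potential for which $z\V'$ has the same principal part at $0$ as $\rho$. Then
$\V$ has degree $d$, $\mu_\V=\rho\sigma$, $y=\rho$ and $\F=0$. We must show that
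\eqref{HOS} is equivalent to $\I(\mu)<\infty$.

\subsubsection*{Local scales}

Let $t=t(x)$, with data $f,a,b$ from Lemma \ref{lem:ext}. By the Fej\'er--Riesz
theorem, $a+\rho=2QQ^\sharp$ for a polynomial $Q$ of degree at most $d$ without
zeros in $\D$. The rational function $P=fQ=b/(2Q^\sharp)$ is bounded in $\D$, has
no finite pole outside $\overline\D$, and is $O(z^{d-1})$ at infinity. So it is a
polynomial, and
\begin{equation}\label{PQ}
f=P/Q,\qquad\deg P<d,\qquad QQ^\sharp-PP^\sharp=\rho .
\end{equation}
Since $P$ is the Taylor polynomial of $fQ$ of order $d-1$, we have
$\|P\|\le C|x|(1+\|P\|)$. Thus $P\to0$ as $x\to0$. As $|Q|\ge|p|$ in $\D$, also
$t_k(x)\to0$ for each $k$. Define
\[
\delta_j(t)=\max_{0\le k<m_j}|P^{(k)}(\zeta_j)|^{1/(m_j-k)},\qquad
\Theta(t)=\max_j\delta_j(t)^{m_j+1}.
\]

We zoom in at $\zeta_j$ by setting $m=m_j$ and $z=\zeta_je^{isu}$. Suppose that
$x\to0$ and $s\to0^+$ along a sequence, with $\delta_j=O(s)$. Taylor's formula
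gives $P=O(s^m)$ for bounded $u$, and the terms of order at least $m$ are
$o(s^m)$. By \eqref{PQ}, $Q=O(s^m)$ for $u\in[0,1]$. Lagrange interpolation at
$d+1$ equally spaced values of $u$ then gives $Q^{(k)}(\zeta_j)=O(s^{m-k})$. So
along a subsequence, $s^{-m}P$ and $s^{-m}Q$ converge, locally uniformly in
$u\in\C$, to polynomials $\hat P$ and $\hat Q$. With the notation
$\hat P^*(u)=\overline{\hat P(\bar u)}$, they satisfy
\begin{equation}\label{limit}
\hat Q\hat Q^*-\hat P\hat P^*=c_ju^{2m}\quad(c_j>0),\qquad
\deg\hat P<m=\deg\hat Q .
\end{equation}
The function $\hat f=\hat P/\hat Q$ is bounded by one in the closed upper
half-plane and vanishes at infinity. If $s=\delta_j$, then $\hat P\ne0$.

We shall use the matrices
\[
T(v)=\frac1{\sqrt{1-|v|^2}}\begin{pmatrix}z&v\\\bar vz&1\end{pmatrix},
\qquad v\in\D .
\]
Acting by M\"obius transformations, they perform the Schur step \eqref{schur}.
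For $z\in\T$ they are automorphisms of $\D$.

\begin{lemma}\label{lem:X}
For $x$ small and $t=t(x)$, write $X_{jk}=X_{p_{jk}}(t_{[0,d]})$. Then
\[
|X_{jk}|^{\tau_{jk}}\le C\,\Theta(t)\quad(0\le k\le m_j),\qquad
\Theta(t)\le C\sum_j\sum_{k=1}^{m_j}|X_{jk}|^{\tau_{jk}} .
\]
\end{lemma}

\begin{proof}
Let $\Pi=T(t_0)\cdots T(t_d)$ and $\kappa=\prod_{k\le d}(1-|t_k|^2)^{-1/2}$.
Expanding the product shows that
$\kappa X_r(t_{[0,d]})=\int r^\sharp\,\Pi_{12}\dd\sigma$. Define
$\binom{P_1}{Q_1}=\Pi^{-1}\binom PQ$. By the Schur algorithm, $P_1$ and $Q_1$ are
polynomials. As $x\to0$ we have $Q_1=Q+o(|P|+|Q|)$ near $\T$. Applying $\sharp$
to one factor at a time gives
\[
\Pi\begin{pmatrix}Q_1^\sharp&P_1\\P_1^\sharp&Q_1\end{pmatrix}
=\begin{pmatrix}z^{d+1}Q^\sharp&P\\z^{d+1}P^\sharp&Q\end{pmatrix},
\qquad\text{hence}\qquad
\Pi_{12}=\frac{PQ_1^\sharp-z^{d+1}Q^\sharp P_1}{\rho}.
\]
Now $\kappa X_r$ is the residue of $r^\sharp\Pi_{12}/z$ at $0$. The function
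$r^\sharp/\rho$ is analytic at $0$, so the second term of $\Pi_{12}$ does not
contribute. The first term gives a rational function which is $O(z^{-2})$ at
infinity. Therefore
\begin{equation}\label{res}
\kappa X_r=-\sum_i\Res_{\zeta_i}\frac{r^\sharp PQ_1^\sharp}{z\rho}.
\end{equation}
For $r=p_{jk}$, the function $r^\sharp/\rho$ has a pole of exact order $m_j+k$ at
$\zeta_j$, and of order $m_i$ at the other $\zeta_i$. Integrate over $|u|=1$ at
scale $s=\delta_i$, or let $s\to0$ if $\delta_i=0$. The residue at $\zeta_j$ is
$O(\delta_j^{m_j+1-k})$ and the others are $O(\Theta)$. This proves the first
bound.

If the second bound fails, there are an index $j$ and a sequence $x\to0$ along
which $\Theta=s^{m+1}$, with $s=\delta_j>0$ and $m=m_j$, and
$X_{jk}=o(s^{m+1-k})$ for $1\le k\le m$. Divide \eqref{res} by $s^{m+1-k}$ and
pass to the limit. Only $\zeta_j$ contributes, and we get
$\Res_0(u^{-m-k}\hat P\hat Q^*)=0$ for $1\le k\le m$. So the coefficients of
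$u^m,\dots,u^{2m-1}$ in $\hat P\hat Q^*$ vanish. But $\hat P\ne0$, so by
\eqref{limit} this product has degree between $m$ and $2m-1$, a contradiction.
\end{proof}

\subsubsection*{Decay of the scales}

In the next two lemmas we assume $\I(\alpha)<\infty$. We fix $j$, and write
$m=m_j$, $\delta(n)=\delta_j(t^n)$ and $H(n,N)=\sum_{k=n}^{n+N-1}h_k$. By
Rakhmanov's theorem $\alpha_n\to0$, so $\delta(n)\to0$.

\begin{lemma}\label{lem:decay}
For all large $K$ the following holds. If $n\ge K$, $r>0$, $N\ge K/r$,
$\delta(n)<2r$ and $H(n,N)<r^{2m+1}/K$, then $\delta(n+N)<r$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $K\to\infty$. With
$s=\delta(n+N)\ge r$ and $H=H(n,N)$, we have
\[
s\to0,\qquad\delta(n)\le2s,\qquad Ns\to\infty,\qquad H=o(s^{2m+1}).
\]
Let $f$, $f'$ and $f''$ be the Schur functions of $t^n$, of
$t'=(\alpha_{[n,n+N-1]},t^{n+N})$ and of $t^{n+N}$; primes are not derivatives
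here. At scale $s$, along a subsequence, $f$ and $f''$ have limits
$\hat f=\hat P/\hat Q$ and $\hat f''\ne0$.

\emph{The function $f'$ is close to $f$.} Let $\mu_\lambda,w_\lambda$ and
$\mu'_\lambda,w'_\lambda$ belong to $\lambda t^n$ and $\lambda t'$. These two
sequences share their first $d$ entries. By \eqref{sr1} and \eqref{rot},
\[
H=\I(\lambda t')-\I(\lambda t^n)=\int\rho\log(w_\lambda/w'_\lambda)\dd\sigma .
\]
Moreover $U_\lambda=\rho/w_\lambda\ge0$, and
$\int U_\lambda w'_\lambda\dd\sigma\le\int U_\lambda\dd\mu'_\lambda
=\int U_\lambda\dd\mu_\lambda=1$. The inequality $v-1-\log v\ge(\sqrt v-1)^2$,
with $v=w'_\lambda/w_\lambda$, gives
\[
\int U_\lambda\big(\sqrt{w'_\lambda}-\sqrt{w_\lambda}\big)^2\dd\sigma\le H .
\]
For $u\in[1,2]$, the quantity $1-|f|^2=\rho/|Q|^2$ is bounded below, and so
$U_\lambda\ge cs^{2m}$ for all $\lambda$. By \eqref{schur},
$\int w_\lambda\dd\sigma(\lambda)=1$ and
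$\int\bar\lambda w_\lambda\dd\sigma(\lambda)=zf$, and likewise for $f'$. The
Cauchy--Schwarz inequality gives
$|f-f'|^2\le4\int(\sqrt{w'_\lambda}-\sqrt{w_\lambda})^2\dd\sigma(\lambda)$. Hence
\begin{equation}\label{close}
\int_1^2|f-f'|^2\dd u\le CHs^{-2m-1}\to0 .
\end{equation}

\emph{Transport to the index $n+N$.} Let $\Pi=T(\alpha_n)\cdots T(\alpha_{n+N-1})$,
so that $f'=\Pi\cdot f''$, and define $\psi=\Pi^{-1}\cdot f$ on $\T$. The
pseudo-hyperbolic distance between $\psi$ and $f''$ equals that between $f$ and
$f'$. For $u\in[1,2]$ the latter is at most $C|f-f'|$. So $\psi\to\hat f''$ in
$L^2[1,2]$.

Up to a scalar,
$\Pi=\left(\begin{smallmatrix}z^NB^\sharp&A\\z^NA^\sharp&B\end{smallmatrix}\right)$,
where $A$ and $B$ are the Wall polynomials \cite[Section 1.3]{Si}. They have degree
less than $N$, the polynomial $B$ has no zero in $\overline\D$, and $A/B$ is the
Schur function of $(\alpha_{[n,n+N-1]},0,0,\dots)$. Thus
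\[
\omega_1=A/B,\qquad\omega_2=z^NB^\sharp/B,\qquad\omega_3=z^NA^\sharp/B
\]
are Schur functions, and $|\omega_1-f'|\le2|z|^N$ in $\D$ by (F1) and the Schwarz
lemma. On $\T$, the definition of $\psi$ reads
\begin{equation}\label{wall}
\bar\psi\,(1-\omega_1\bar f)=\omega_2\bar f-\omega_3 .
\end{equation}

\emph{The limit.} As functions of $u$, the $\omega_i$ and $f'$ lie in the unit ball
of $H^\infty$ of the upper half-plane. Along a subsequence they converge
weak-$*$ on $\R$, and hence pointwise in the half-plane. By \eqref{close} and
boundary uniqueness, the limit of $f'$ is $\hat f$. Since
$|z|^N=e^{-Ns\Im u}\to0$, the limit of $\omega_1$ is also $\hat f$. In
\eqref{wall}, the functions $\psi$ and $f$ converge strongly on $[1,2]$. We may
therefore pass to the limit, and by \eqref{limit} we find
\[
c_ju^{2m}(\hat f'')^*=\hat Q\,(\hat\omega_2\hat P^*-\hat\omega_3\hat Q^*)
\qquad\text{a.e.\ on }[1,2].
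\]
Both sides are quotients of bounded analytic functions in the upper half-plane,
so the identity holds there. The right side has no pole there. So the rational
function $\hat f''$ has no pole in the lower half-plane. It is bounded in the
closed upper half-plane and vanishes at infinity. Hence $\hat f''=0$, a
contradiction.
\end{proof}

\begin{lemma}\label{lem:count}
We have $\sum_n\delta(n)^{2m+2}<\infty$.
\end{lemma}

\begin{proof}
Fix an integer $K$ as in Lemma \ref{lem:decay}. For $l\ge0$ consider the finite
numbers
\[
A_l=\#\{n\ge K:\delta(n)\ge2^{-l}\},\qquad
B_l=\#\{n\ge0:H(n,K2^l)\ge2^{-l(2m+1)}/K\}.
\]
Lemma \ref{lem:decay}, with $r=2^{-l}$ and $N=K2^l$, gives
$A_l\le A_{l-1}+B_l+K2^l$. We need $\sum_l2^{-l(2m+2)}A_l<\infty$, so it is enough
to prove that $\sum_l2^{-l(2m+2)}B_l<\infty$.

Call an interval $[iK2^l,(i+1)K2^l)$ \emph{heavy of level $l$} if the sum of $h_k$
over it is at least $2^{-l(2m+1)}/(2K)$. If $n$ is counted by $B_l$, then
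$[n,n+K2^l)$ meets a heavy interval of level $l$. So $B_l$ is at most $2K2^l$
times the number of such intervals. Each heavy interval contains a minimal one.
The minimal ones are disjoint, and each lies in at most one interval of any given
level. Therefore
\[
\sum_l2^{-l(2m+2)}B_l\le2K\sum_{\text{heavy}}2^{-l(2m+1)}
\le4K\sum_{\text{minimal}}2^{-l(2m+1)}\le8K^2\sum_kh_k<\infty .\qedhere
\]
\end{proof}

\subsubsection*{End of the proof}

Put $\varepsilon_n=|\alpha_{n+d}-t^n_d|$, $\Theta_n=\Theta(t^n)$ and
$Y_{jk}(n)=X_{p_{jk}}(\alpha_{[n,n+d]})$. The windows $\alpha_{[n,n+d]}$ and
$t^n_{[0,d]}$ differ only in their last entry, so
\begin{equation}\label{XY}
Y_{jk}(n)=X_{p_{jk}}(t^n_{[0,d]})+O(\varepsilon_n).
\end{equation}

Suppose that $\I(\mu)<\infty$. Then $\alpha_n\to0$, $(\varepsilon_n)\in\ell^2$ by
Theorem \ref{thm:gem}, and $(\Theta_n)\in\ell^2$ by Lemma \ref{lem:count}. By
\eqref{XY} and Lemma \ref{lem:X},
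$|Y_{jk}(n)|^{\tau_{jk}}\le C(\Theta_n+\varepsilon_n)$ for large $n$. This gives
\eqref{HOS}.

Conversely, assume \eqref{HOS}. By partial fractions, the $p_{jk}$ span all
polynomials of degree at most $d$. For $r=1$ we have $X_r(x)=x_0$. Hence
$\alpha_n\to0$, and so $\varepsilon_n\to0$. The function $X_p(x)$ is affine in
$x_d$, with a slope tending to $\bar p_d\ne0$ as $x\to0$. For large $n$, the two
bounds of Lemma \ref{lem:X} and \eqref{XY} therefore give
\[
\varepsilon_n\le C\big(|X_p(\alpha_{[n,n+d]})|+\Theta_n\big),\qquad
\Theta_n\le C\sum_j\sum_{k=1}^{m_j}
\big(|Y_{jk}(n)|^{\tau_{jk}}+\varepsilon_n^{\tau_{jk}}\big).
\]
Since $\tau_{jk}>1$ for $k\ge1$, the terms $\varepsilon_n^{\tau_{jk}}$ are
$o(\varepsilon_n)$ and can be absorbed. We obtain
\[
\varepsilon_n\le C\sum_j\sum_{k=0}^{m_j}|Y_{jk}(n)|^{\tau_{jk}},
\]
and the right side is in $\ell^2$. By Theorem \ref{thm:gem}, $\I(\mu)<\infty$. \qed

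\end{document}
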